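\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Non-Collision Singularities of Classical Atoms]{On Non-Collision Singularities of Classical Atoms with Three or More Electrons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Painlev\'e's problem is considered for the classical atom, that is, for a nucleus of charge $Z$ and mass $M$ and $N$ electrons moving under Coulomb forces. For $N\le2$ every singularity is known to be a collision. It is proved that, for all large $Z$ and every $N\ge3$, there are solutions which become unbounded in finite time without any collision. The mass can be anywhere between $Z$ and $e^Z$, a range which contains the physical ratio of mass to charge. In particular, the result covers heavy neutral atoms and the charged four-body problem. In the solutions constructed, a one-electron ion shuttles between two electrons and reverses its course by passing near triple collision. The passage is controlled by a slow drift along a normally hyperbolic manifold of radial motions, followed by one Rutherford scattering.
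\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Kato \cite{Kato}, the quantum evolution of an atom exists for all time. The classical evolution does not, because the particles can collide. For gravitating bodies there is a second way in which a solution can end: the bodies can spread to infinity in finite time without ever colliding. Painlev\'e conjectured this in 1897 \cite{Painleve}, and the proof for four bodies took more than a century. The purpose of this paper is to show that the same thing happens in an atom.

Let $q_0$ be the position of a nucleus of charge $Z$ and mass $M$, and let $q_1,\dots,q_N$ be the positions of electrons of charge $-1$ and mass $1$. With $\Phi(x)=x/|x|^3$, the equations of motion are
\begin{equation}\label{eq:atom}
M\ddot q_0=Z\sum_{i\ge1}\Phi(q_i-q_0),\qquad
\ddot q_i=-Z\Phi(q_i-q_0)+\sum_{j\ne0,i}\Phi(q_i-q_j).
\end{equation}

\begin{definition}
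A collision-free solution on $[0,t^+)$, with $t^+<\infty$, has a \emph{non-collision singularity} if the positions do not all converge as $t\to t^+$.
\end{definition}

The classical description of such solutions holds for charges of either sign.

\begin{thm}[Painlev\'e, von Zeipel; see \cite{FK,DQ} for charges]\label{thm:PZ}
At a non-collision singularity the least mutual distance tends to $0$ and the greatest tends to $\infty$.
\end{thm}

It follows that at least four bodies are needed. With three, the closest pair would eventually be always the same. The third body would then have bounded acceleration relative to the centre of mass of that pair, and could not escape in finite time. So atoms with $N\le2$ have no non-collision singularities, and the following question remains.

\begin{problem}[Painlev\'e's problem for atoms]\label{prob}
Does \eqref{eq:atom} have non-collision singularities when $N\ge3$?
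\end{problem}

The published constructions known to us all concern gravitation. Mather and McGehee \cite{MM} found unbounded collinear solutions that pass through regularised binary collisions. Xia \cite{Xia} gave collision-free examples with five bodies, and Gerver \cite{G1} gave planar examples with many bodies. The four-body case was settled by Xue \cite{Xue}, on the basis of a model of Gerver \cite{G2} and work with Dolgopyat \cite{XD}. Gerver, Huang and Xue \cite{GHX} found a second four-body mechanism, which allows comparable masses. For charges, Fleischer and Knauf \cite{FK} and Duignan and Quaschner \cite{DQ} developed the theory of collisions. The possibility of non-collision singularities for charged particles is left as a question in the conclusion of \cite{DQ}.

An atom leaves little room for the known mechanisms. There is only one heavy body, so a light messenger has no second heavy body to bounce off. The light bodies are identical and repel each other, so they cannot form a binary.

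In this paper Problem \ref{prob} is solved for heavy atoms. The main result, Theorem \ref{thm:main}, states that for every $K\ge1$ there is a $Z_0$ such that \eqref{eq:atom} has a planar non-collision singularity whenever
\begin{equation}\label{eq:range}
Z\ge Z_0,\qquad Z/K\le M\le e^{KZ},\qquad N\ge3.
\end{equation}
Real nuclei have $M/Z$ of a few thousand, so $K=1$ already covers the physical ratio. The bound on $N$ is sharp, and $N=Z$ is allowed. No value of $Z_0$ is computed, so nothing is claimed about any particular element.

The messenger in our solutions is the heavy body. The nucleus carries one bound electron, and this ion travels between two free electrons. Each time it reaches one of them, the three particles fall almost to triple collision. The free electron is thrown back so fast that the recoil reverses the ion and sends it after the other one. A binary messenger driven by near triple collisions also appears in \cite{GHX}. The use of an elastic encounter of two light bodies to tighten an orbit around a heavy one is due to Gerver \cite{G2}.

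Section \ref{sec:coord} introduces coordinates. Section \ref{sec:uncoupled} treats the limit $Z=\infty$, in which the electrons follow Kepler orbits and collide elastically. Section \ref{sec:passage} describes the passage near triple collision for large $Z$. To leading order this is a pair of simultaneous Kepler collisions. Following Elbialy \cite{Elbialy} and Duignan and Dullin \cite{DD}, Kepler integrals are used as coordinates there, and the passage is split into a hyperbolic part and a regular part. Section \ref{sec:existence} glues infinitely many passages together by a topological argument and excludes binary collisions.

\section{Coordinates Near Triple Collision}\label{sec:coord}

\subsection{Relative Vectors}

Identify the plane with $\C$, and write $x\cdot y=\re(\bar xy)$ and $x\times y=\im(\bar xy)$. Put
\[
\mu=\frac1{M+1},\qquad \nu=1-\mu,\qquad \eta=\frac\nu Z,\qquad \kappa=\frac ZM,\qquad\text{so that }\mu=\kappa\eta.
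\]
After a constant rescaling of time, \eqref{eq:atom} becomes
\[
\ddot q_0=\mu\sum_{i\ge1}\Phi(q_i-q_0),\qquad \ddot q_i=-\nu\Phi(q_i-q_0)+\eta\sum_{j\ne0,i}\Phi(q_i-q_j).
\]
These equations keep their form if length is measured in units of $a$ and time in units of $a^{3/2}$. We then say that we work \emph{in units $a$}.

The nucleus and electron 1 form the \emph{ion}. Let $z=q_1-q_0$, let $c=q_0+\mu z$ be the centre of mass of the ion, and let $Q=q_2-c$. Write $r=|z|$ and $R=|Q|$. When no other electrons are present,
\begin{equation}\label{eq:three}
\begin{aligned}
\ddot z&=-\Phi(z)+\eta F,\qquad F=-\Phi(Q-\nu z)-\kappa\Phi(Q+\mu z),\\
\ddot Q&=(1+\mu)\bigl(\eta\Phi(Q-\nu z)-\nu\Phi(Q+\mu z)\bigr).
\end{aligned}
\end{equation}

\subsection{Kepler Integrals and Levi-Civita Regularisation}

For a forced Kepler motion $\ddot x=-\Phi(x)+f$, define
\begin{equation}\label{eq:integrals}
h=\frac{|\dot x|^2}2-\frac1{|x|},\qquad G=x\times\dot x,\qquad
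A=\frac x{|x|}+iG\dot x=\frac x{|x|}\Bigl(1-\frac{G^2}{|x|}+iG\frac{d|x|}{dt}\Bigr).
\end{equation}
Then $|A|^2=1+2hG^2$, and
\begin{equation}\label{eq:rates}
\dot h=f\cdot\dot x,\qquad \dot G=x\times f,\qquad \dot A=iGf+i\dot G\dot x.
\end{equation}
The vector $A$ points away from the pericentre. We call $g=\arg A$ the \emph{axis}. Subscripts $z$ and $Q$ indicate which vector is meant. System \eqref{eq:three} conserves $\nu G_z+(1+\mu)^{-1}G_Q$ and the energy
\begin{equation}\label{eq:energy}
E=\nu h_z+\frac{h_Q}{1+\mu}+\Bigl(\frac1{(1+\mu)R}-\frac\nu{|Q+\mu z|}\Bigr)+\frac\eta{|Q-\nu z|}.
\end{equation}

During the construction, collisions $z=0$ are regularised by the Levi-Civita transformation. They are shown not to occur at the very end. As long as no other pair collides, the regularised solutions depend continuously on the initial state and on the forces. Where $h_z<0$ and $A_z\ne0$, the quantities $h_z,G_z,g_z$ and the mean anomaly $\ell$ (mod $2\pi$) are continuous coordinates for the regularised state of $z$.

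\begin{lemma}\label{lem:forced}
Consider a forced Kepler motion on an interval of length at least $1$, with $|h+\frac12|\le\frac14$ and $|G|\le\frac12$ initially. Suppose that $|f|\le\phi(t)$, where $\phi$ changes by at most a factor $4$ on each unit interval and $\int\phi$ is small. Then $h$, $G$ and $A$ change by $O(\int\phi)$. The average rate of $\ell$ differs from $(-2h)^{3/2}$ by a quantity that tends to $0$ with $\int\phi$.
\end{lemma}

\begin{proof}
While $|h+\frac12|\le\frac13$, both $|x|$ and $|x||\dot x|$ are bounded. The identity $\frac d{dt}(x\cdot\dot x)=\frac12|\dot x|^2+h+x\cdot f$ then bounds $\int|\dot x|\,dt$ on unit intervals. The first claim follows from \eqref{eq:rates}. The second follows from continuous dependence on $f$ over intervals of length between $1$ and $2$.
\end{proof}

\subsection{The Order of the Constants}

Fix $K$. It suffices to take any sequence of pairs $(Z,M)$ with $Z\to\infty$ and $Z/K\le M\le e^{KZ}$, along which $\kappa$ converges, and to prove the result for all its late terms. The symbol $o(1)$ refers to this limit, in which $\eta\to0$, and is uniform in all parameters. The constants are chosen in the order
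\[
\chi_0,\quad \delta,\quad \eps_0,\quad L,\quad \eta,\quad \eps.
\]
Only $\eps$ depends on $N$. Constants $C$ may depend on the first four. The constants in $O(\delta)$ and $O(\delta^2)$ depend only on $\chi_0$.

\section{The Uncoupled Problem}\label{sec:uncoupled}

In this section $\eta=\mu=0$, and $\kappa$ denotes its limiting value.

\subsection{Elastic Meetings}

A \emph{meeting} is an elastic collision of the two electrons at the point $1\in\C$, where they arrive on parabolas. Electrons 2 and 1 arrive with the respective velocities
\[
v_+=\sqrt2\,e^{i(b+\chi)/2},\qquad v_-=-\sqrt2\,e^{i(b-\chi)/2}.
\]
By \eqref{eq:integrals} their parabolas have axes $b+\chi$ and $b-\chi$. They leave with velocities $w$ and $u$, where $u$ lies on the circle with diameter $[v_-,v_+]$ and $w=v_++v_--u$. A meeting is thus described by the three parameters $b$, $\chi$ and $u$.

Suppose that $s^2=2-|u|^2>0$. Then electron 1 is left on an ellipse with semi-major axis $s^{-2}$, and electron 2 escapes with asymptotic velocity $se^{i\theta}$. Evaluating $A$ at the meeting and at infinity gives $e^{i\theta}(1+is\im w)=1+iw\im w$. Since $|w|^2=2+s^2$, this is equivalent to
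\begin{equation}\label{eq:theta}
\tan\frac\theta2=\frac{\im w}{\re w+s}.
\end{equation}

For $\eta>0$ the electrons exert a torque on each other. If $Q$ makes the angle $\varphi$ with $z$, the limiting value of $-z\times F$ is
\[
m(r,R,\varphi)=rR\sin\varphi\,\bigl(|Re^{i\varphi}-r|^{-3}+\kappa R^{-3}\bigr).
\]
Put $V(\gamma)=m(1,1,\gamma)$. This function is positive on $(0,\pi)$, tends to $\infty$ at $0$, and has a simple zero at $\pi$. Section \ref{sec:passage} will show that the angle between the two axes drifts according to
\begin{equation}\label{eq:drift}
\gamma'=2V(\gamma).
\end{equation}
Given $\tau>0$, let $\Gamma(\chi)$ be the value at time $\tau$ of the solution with initial value $2\chi$.

\subsection{The Reference Meeting}

\begin{lemma}\label{lem:reference}
For every sufficiently small $\chi_0>0$ there are $\tau\ge2K+2$ and a meeting with $\chi=\chi_0$, $u<0$ and $s>0$ that has the following properties. Let $\theta_0$ be its value of $\theta$, and put $\gamma_0=\pi-\theta_0$.
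\begin{enumerate}[(i)]
\item $\Gamma(\chi_0)=\gamma_0$, and
\[
x_1=\theta-\theta_0,\qquad x_2=\im u,\qquad x_3=\theta-b-\tfrac12\Gamma(\chi)
\]
are local coordinates on the set of meetings which vanish at this meeting.
\item $|\partial\Gamma/\partial x_1|<\frac18$ at $x=0$.
\item The two electrons do not meet at any earlier or later time.
\end{enumerate}
Moreover, $\theta_0\sim\sqrt2\chi_0$ and $s\to0$ as $\chi_0\to0$.
\end{lemma}

\begin{proof}
Take $b$ near $-\pi/2$ and $\chi$ small. The sum $v_++v_-$ equals $2\sqrt2\,i\sin(\chi/2)e^{ib/2}$. The circle of admissible $u$ crosses the negative real axis transversally, at the negative root of
\[
u^2-u\re(v_++v_-)-2\cos\chi=0.
\]
At this root $s^2=-2\chi\sin(b/2)+O(\chi^2)>0$. By \eqref{eq:theta}, $\theta$ is analytic in $(b,\sqrt\chi)$ there, and
\[
\theta=2\chi\cos(b/2)+O(\chi^{3/2}).
\]
For $\chi=\chi_0$ the equation $b=\frac32\theta-\frac\pi2$ therefore has a solution $b_0=-\frac\pi2+O(\chi_0)$. It says that $\theta_0=b_0+\gamma_0/2$. Define $\tau=\int_{2\chi_0}^{\gamma_0}d\gamma/2V(\gamma)$, so that $\Gamma(\chi_0)=\gamma_0$ and $x=0$. As $\chi_0\to0$ we have $\tau\to\infty$ and $\Gamma'(\chi_0)=2V(\gamma_0)/V(2\chi_0)\to0$. On $\{x_2=0\}$,
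\[
\frac{\partial(x_1,x_3)}{\partial(b,\chi)}\longrightarrow\begin{pmatrix}0&\sqrt2\\-1&\sqrt2\end{pmatrix}.
\]
This proves (i) and (ii).

After the meeting, electron 1 stays on the half-line $[0,\infty)$, while the polar angle of electron 2 lies in $(0,\theta_0)$. Before it, the electrons turn around the origin in opposite senses, electron 1 through a total angle $|b_0-\chi_0|<\pi$. If they had met earlier, they would have joined the same two points in the same time by parabolic arcs of angles $\alpha<\pi$ and $2\pi-\alpha$. Euler's equation for parabolic motion gives these two times as
\[
\tfrac16\bigl((\Sigma+l)^{3/2}\mp(\Sigma-l)^{3/2}\bigr),
\]
where $\Sigma$ is the sum of the two radii and $l<\Sigma$ is the chord. The times differ, which proves (iii).
\end{proof}

\subsection{The Torque Integrals}

Two integrals will decide whether the bound electron hits the nucleus. Let $r_E(t)$ be the radial Kepler orbit of energy $E<0$ that leaves the origin at $t=0$. The \emph{incoming torque} is
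\[
I(\gamma,E)=\int_0^\infty m\bigl(r_E(t),(9t^2/2)^{1/3},\gamma\bigr)\,dt.
\]
Next, follow the Kepler orbits $z(t)$ and $Q(t)$ after the meeting $x$, in units $s^{-2}$ and with $t=0$ at the meeting. The \emph{outgoing torque} is
\[
J_x(t)=-\int_t^\infty z\times F\,dt,\qquad t>0.
\]
For $x=0$ the function $J_0$ is decreasing, and $z$ vanishes at times $t_1<t_2<\dots$ spaced by $2\pi$.

\begin{lemma}\label{lem:torque}
If $\chi_0$ is small enough, then $J_0(t_1)>I(\gamma_0,-\frac12)>J_0(t_2)$.
\end{lemma}

\begin{proof}
Let $\chi_0\to0$. The outgoing orbits tend to the radial ellipse $r=r_{-1/2}$ and to the radial hyperbola $R$ of energy $\frac12$, both leaving the origin at $t=0$. Also $t_1\to0$ and $t_2\to2\pi$. The polar angle $\varphi$ of $Q$ satisfies $\theta_0-\varphi(t)=G_Q\int_t^\infty R^{-2}dt$, where $G_Q=s\im w=O(s\theta_0)$. Hence $\varphi(t)/\theta_0\to1$ for each $t>0$, and
\[
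m/\theta_0\to rR\bigl((R-r)^{-3}+\kappa R^{-3}\bigr).
\]
Near $t=0$ the radii are of order $t^{2/3}$ and $R-r=O(t^{4/3})$, so the limit is not integrable. By Fatou's lemma, $J_0(t_1)/\theta_0\to\infty$. Since $r\le2$ and $R\ge t$, dominated convergence gives
\[
\lim\frac{J_0(t_2)}{\theta_0}\le\int_{2\pi}^\infty\Bigl(\frac{2t}{(t-2)^3}+\frac{2\kappa}{t^2}\Bigr)dt<0.58+0.32\kappa.
\]

Now let $R=(9t^2/2)^{1/3}$. Then
\[
\lim\frac{I(\gamma_0,-\frac12)}{\theta_0}=\int_0^\infty rR\bigl((R+r)^{-3}+\kappa R^{-3}\bigr)dt<\infty.
\]
On $[0,\pi]$ the function $r^{3/2}$ is concave, so $y=r/R$ decreases from $1$ to $2(9\pi^2/2)^{-1/3}>\frac12$. In terms of the eccentric anomaly $\xi$, for which $dt=r\,d\xi$, this interval contributes
\[
\int_0^\pi y^2\bigl((1+y)^{-3}+\kappa\bigr)d\xi\ge\pi\Bigl(\frac2{27}+\frac\kappa4\Bigr)\ge0.23+0.78\kappa.
\]
For $t\ge2\pi$, use that $r$ has mean value $\frac32$, that $R/(R+2)^3$ is decreasing, and that $R(4\pi)<9$. As $dt=\sqrt{R/2}\,dR$, this interval contributes at least
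\[
\frac32\int_{4\pi}^\infty\frac{R\,dt}{(R+2)^3}\ge\frac3{2\sqrt2}\Bigl(\frac9{11}\Bigr)^{3/2}\int_9^\infty\frac{dR}{(R+2)^{3/2}}>0.47.
\]
The sum $0.70+0.78\kappa$ exceeds $0.58+0.32\kappa$.
\end{proof}

Fix such a $\chi_0$, and with it $\tau$. For small $\delta$ let
\[
\cX=\{|x_1|\le\delta,\ |x_2|\le\delta^2,\ |x_3|\le\delta^2\}.
\]
On $\cX$, Lemma \ref{lem:reference}(iii) persists by continuity, since the electrons are far apart at large times. By part (ii),
\begin{equation}\label{eq:Gamma}
|\Gamma-\gamma_0|\le\delta/4\quad\text{on }\cX.
\end{equation}
By Lemma \ref{lem:torque} and continuity, there is a $\sigma>0$ such that the outgoing orbits satisfy
\begin{equation}\label{eq:nocoll}
\max\bigl\{|z(t)|,\ |J_x(t)-I(\gamma,E)|\bigr\}\ge\sigma
\end{equation}
whenever $t>0$, $x\in\cX$, $|\gamma-\gamma_0|\le2\delta$ and $|E+\frac12|\le2\delta$.

\section{Passage Near Triple Collision}\label{sec:passage}

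We return to system \eqref{eq:three} with $\eta>0$. Let $\eps_0$ be small, let $L$ be large, and put $k_0=\eps_0/2L$. The solutions of interest are labelled by
\[
\omega=(x,\lambda,k,E)\in\cS=\cX\times[-2,2]\times[-k_0,k_0]\times[-1,-\tfrac14].
\]
They have energy $E$, and their electrons meet at the distance $\rho=e^{\lambda-\tau/\eta}$ from the nucleus. Since $\tau\ge2K+2$ and $M\le e^{K/\eta}$,
\begin{equation}\label{eq:rho}
\sqrt\rho=o(\mu),\qquad\text{and hence}\qquad\sqrt\rho=o(\eta).
\end{equation}

\subsection{The Close Encounter}

Work in units $\rho$. Multiply the velocities $v_+$ and $v_-$ of the meeting $x$ by $\sqrt{1+k}$ and $\sqrt{1+k'}$, so that their Kepler energies become $k$ and $k'$. Let $U_{\rm in}=v_+-v_-$, and let $U_{\rm out}$ be the vector of the same length in the direction of $w-u$. These vectors are distinct. So there is a unique Rutherford orbit $\tilde d''=2\Phi(\tilde d)$ that has these asymptotic velocities and has its pericentre at time $0$. With $d=q_2-q_1$ and $y=\frac12(q_1+q_2)-q_0$, define the solution $\omega$ by the initial conditions
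\[
y=1,\qquad \dot y=\tfrac12(v_++v_-),\qquad d=\eta\tilde d(0),\qquad \dot d=\tilde d'(0).
\]
As a function of the parameters, its energy tends to $k+k'$ in $C^1$. By the implicit function theorem we can choose $k'=-k+o(1)$, continuously in $\omega$, so that the energy is $\rho E$. This is $E$ in the original units.

\begin{lemma}\label{lem:rutherford}
As $\eta\to0$, the solution $\omega$ converges to the Kepler orbits that collide elastically at the point $1$ at time $0$, with relative velocities $U_{\rm in}$ before and $U_{\rm out}$ after. The positions converge on every bounded time interval on which these orbits do not meet again. Away from $t=0$ the regularised states converge too. There is no collision near $t=0$.
\end{lemma}

\begin{proof}
While $|y-1|$ and $|d|$ are at most $\frac14$, we have $\ddot y=O(1)$ and $\ddot d=2\eta\Phi(d)+O(1)$. Hence $d(\eta t)/\eta\to\tilde d(t)$ in $C^1$ on bounded intervals. For large $S$ and small $\eta$, both $\dot d$ and $d/t$ are therefore as close as we wish to $U_{\rm out}$ at $t=\eta S$. As long as $|\dot d-U_{\rm out}|\le\frac12|U_{\rm out}|$ we have $|d|\ge\frac12|U_{\rm out}|t$. The repulsion then has integral $O(1/S)$ over $t\ge\eta S$. So this inequality persists up to a small fixed time $t_0$, and on $[\eta S,t_0]$ the Kepler equations are perturbed by forces of integral $O(1/S+\eta)$. Letting $\eta\to0$ and then $S\to\infty$ gives convergence at $t_0$. Beyond $t_0$ the perturbation is regular. Negative times are treated in the same way.
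\end{proof}

\subsection{The Fall}

We now follow the solution backwards, from the scale $\rho$ to the distance
\[
D=\mu^{-3}.
\]
For $\eta=0$, the pairs of radial parabolas with equal radii become equilibria in McGehee's blow-up \cite{McGehee}. They form a normally hyperbolic manifold, parametrised by the two axes. The solution stays near this manifold for a blown-up time $\tau/\eta$, which is long enough for the repulsion to move the axes. The proof below uses an isolating block in the sense of Conley and Easton \cite{CE}.

\begin{proposition}\label{prop:fall}
For small $\eta$ there is a continuous function $\Theta(\omega,h_*)$ on $\cS\times[0,\mu^2]$ that has the sign of $k$ when $k=\pm k_0$. If $\Theta=0$, then $k=o(1)$, and the solution $\omega$ comes from $R=D$ to the meeting without collision. At $R=D$ it satisfies $\dot R<0$ and
\begin{gather*}
h_Q=h_*,\qquad h_z=E+o(1),\qquad G_z=\eta\bigl(I(\Gamma,E)+o(1)\bigr),\qquad G_Q=O(\eta),\\
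\arg(-\dot Q)=b+\tfrac12\Gamma+o(1),\qquad g_z=b-\tfrac12\Gamma+o(1),
\end{gather*}
where $\Gamma=\Gamma(\chi)$. The time and the state at $R=D$ are continuous on $\{\Theta=0\}$, and the mean anomaly there has a continuous real lift.
\end{proposition}

\begin{proof}
Reverse time. This changes the signs of $G_z$ and $G_Q$ and leaves the energies and axes unchanged.

\emph{Step 1: entering the block.} Put $R_0=L\rho$. The limit orbits of Lemma \ref{lem:rutherford} have non-zero angular momenta. For large $L$ the number $k$ is small, so by Lemma \ref{lem:reference}(iii) they do not meet again within a given bounded distance. At larger distances, up to $L$, they lie near their distinct axes by \eqref{eq:integrals}. After rescaling by $L$ they approach radial orbits from the origin with energies $\pm Lk$, where $|Lk|\le\eps_0/2$. Hence the solution reaches $R=R_0$ without collision, and there
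\begin{equation}\label{eq:start}
\begin{gathered}
\dot r>0,\qquad \dot R>0,\qquad R/2<r<2R,\qquad |G_z|+|G_Q|\le4\sqrt\rho,\\
h_Q=(k+o(1))/\rho,\qquad g_Q,\,g_z=b\pm\chi+O(k)+o(1).
\end{gathered}
\end{equation}
Follow the solution further until equality first holds in one of
\begin{equation}\label{eq:block}
R|h_Q-h_*|\le\eps_0,\qquad R\le D.
\end{equation}
We claim that, up to this time,
\begin{equation}\label{eq:boot}
r<3R,\qquad G_z^2+G_Q^2<\eps_0\min(R,1),\qquad \chi_0<\arg Q-g_z<\tfrac32\pi.
\end{equation}
This is true at $R_0$. Suppose that \eqref{eq:block} and the weak form of \eqref{eq:boot} hold until $R=R_1$. We show that \eqref{eq:boot} is still strict at $R_1$.

\emph{Step 2: the integrals.} We have $\dot R^2=2h_Q+2/R-G_Q^2/R^2\ge1/R$, so $R$ can be used as the independent variable. Also $|\dot Q|\le2\dot R$. In \eqref{eq:energy} the bracket is $O(\eta/R)$ and the last term is positive. Therefore $h_z\le2\eps_0/R$ and $r|\dot z|^2\le3$. If $r\ge R/2$, then \eqref{eq:integrals} gives $\arg z=g_z+O(\sqrt{\eps_0})$, with an absolute constant. In all cases, then, $|Q-\nu z|\ge R/C$. Consequently both $z$ and $Q$ are Kepler motions forced by $O(\eta/R^2)$, and
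\begin{equation}\label{eq:hz}
h_z=E-h_Q+O(\eta+\eta/R).
\end{equation}
In particular $|A_z|\ge\frac12$, and $r\le8$ when $R\ge1$. Write $\hat R=\min(R,1)$, and let a prime denote $d/dR$. From \eqref{eq:rates} and the conservation of angular momentum,
\begin{equation}\label{eq:bounds}
|h_Q'|\le\frac{C\eta}{R^2},\qquad |G_z'|+|G_Q'|\le\frac{C\eta\hat R}{R^{3/2}},\qquad |g_z'|\le\frac{C\eta\hat R^{1/2}}{R^{3/2}},\qquad |(\arg Q)'|\le\frac{|G_Q|}{R^{3/2}}.
\end{equation}
Integration gives
\begin{equation}\label{eq:G}
|G_z|+|G_Q|\le4\sqrt\rho+C\eta\hat R^{1/2}.
\end{equation}
For large $L$ this proves the second inequality in \eqref{eq:boot}. The first follows from
\begin{equation}\label{eq:ratio}
\frac{d(r^{3/2})}{d(R^{3/2})}=\frac{\sqrt r\,\dot r}{\sqrt R\,\dot R}\le\sqrt3,
\end{equation}
which gives $r\le2R$. It also follows from \eqref{eq:bounds} and \eqref{eq:G} that $g_z$ and $\arg Q$ change by only $o(1)$ on the whole range $R\ge\eps_0$.

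\emph{Step 3: the drift.} Let $R\le\min(R_1,\eps_0)$. Integrating $h_Q'$ from $R_1$ and using \eqref{eq:hz} gives
\[
R|h_Q|+R|h_z|\le C(\eta+R/R_1+R).
\]
By \eqref{eq:block} and \eqref{eq:hz} the left side is also $O(\eps_0)$, with an absolute constant. So, while $r\ge R/3$, both $r\dot r^2$ and $R\dot R^2$ equal $2+O(\eps_0)$. Hence $\dot r$ stays positive and the quotient in \eqref{eq:ratio} is $1+O(\eps_0)$, which keeps $r\ge R/2$. More precisely, the quotient is $1+O(\eta+R_0/R+R/R_1+R)$. Integrating it, we find that the distance from the manifold of equilibria,
\[
\Delta=\eta+R|h_z|+R|h_Q|+\frac{|G_z|+|G_Q|}{\sqrt R}+\Bigl|\frac rR-1\Bigr|,
\]
satisfies $\Delta\le C(\eta+\sqrt{R_0/R}+R/R_1+R)$. Since $\eta\log(1/\rho)$ is bounded, $\int\Delta\,dR/R\le C$.

Put $\gamma=g_Q-g_z$. By \eqref{eq:integrals}, $\arg Q-\arg z=\gamma+O(\Delta)$. Therefore
\[
R\dot G_z=-\eta\bigl(V(\gamma)+O(\Delta)+o(1)\bigr),\qquad \dot G_Q=-\nu(1+\mu)\dot G_z.
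\]
By \eqref{eq:integrals} and \eqref{eq:rates}, $\dot g_z=\im(\dot A_z/A_z)=\dot r\dot G_z+O(\eta\Delta R^{-3/2})$, and similarly for $Q$. As $\dot r/\dot R=1+O(\Delta)$, we obtain
\[
Rg_z'=-\eta\bigl(V(\gamma)+O(\Delta)+o(1)\bigr),\qquad Rg_Q'=\eta\bigl(V(\gamma)+O(\Delta)+o(1)\bigr).
\]
The slow time $\eta\log(R/R_0)$ is at most $\tau+o(1)$, and the integrals of the error terms are $o(1)$. By Gronwall's inequality, up to errors $o(1)$, the sum $g_Q+g_z$ is constant and $\gamma$ follows \eqref{eq:drift} in the slow time. Solutions of \eqref{eq:drift} increase and stay below $\pi$. Moreover $\arg Q=g_Q+O(\sqrt{\eps_0})$. With the last remark of Step 2, this proves the third inequality in \eqref{eq:boot}, and so the claim.

\emph{Step 4: leaving the block.} When $R|h_Q-h_*|=\eps_0$, the derivative of this quantity is at least $(\eps_0-C\eta)/R>0$. The exit time from \eqref{eq:block} is therefore continuous in $(\omega,h_*)$. Define $\Theta$ as the value of $R(h_Q-h_*)$ at the exit. By \eqref{eq:start} and \eqref{eq:bounds}, $h_Q-h_*=(k+o(1))/\rho$ throughout. This gives the sign of $\Theta$ for $k=\pm k_0$.

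Suppose that $\Theta=0$. Then $k=o(1)$, the exit is at $R=D$, and $|h_Q-h_*|\le C\eta/R$ throughout. At $R=\eps_0$ the slow time is $\tau+o(1)$, and $\arg Q=g_Q+o(1)$ by \eqref{eq:G}. Step 3 now gives the stated angles, because the angle between $Q$ and $\dot Q$ at $R=D$ is at most $|G_Q|/\sqrt D$. The values of $h_z$ and $G_Q$ follow from \eqref{eq:hz} and \eqref{eq:G}.

The time needed to reach a radius $R$ is at most $R^{3/2}$, and $r\le2R$. So on compact subsets of $t>0$ the vectors $Q$ and $z$ approach the radial parabola and the radial ellipse $r_E$, which leave the origin at $t=0$ at the mutual angle $\Gamma$. By \eqref{eq:rho}, and dominated convergence with the bound \eqref{eq:bounds},
\[
G_z(t)=-\eta\Bigl(\int_0^tm\bigl(r_E,(9t^2/2)^{1/3},\Gamma\bigr)\,dt+o(1)\Bigr)
\]
uniformly in $t$. This gives the value of $G_z$ at $R=D$ in the original direction of time. It also shows that $G_z\ne0$, and hence $z\ne0$, for $R\ge\eps_0$. For $R\le\eps_0$ we have $r\ge R/2$. The other two distances are at least $R/C$, so there is no collision.

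Finally, $h_z<0$ for $R\ge\eps_0$, and $\dot r\ne0$ at $R=\eps_0$. Choose the mean anomaly in $(-\pi,\pi)$ at that point and continue it along the solution. This gives the lift.
\end{proof}

\section{Existence of Non-Collision Singularities}\label{sec:existence}

\subsection{Geometric Sketch of Proof}

The nucleus and electrons 1, 2 and 3 are called \emph{active}. The other electrons are \emph{spectators}. For each pair that contains a spectator, replace the Coulomb potential by a smooth radial potential which agrees with it at distances at least $1$. All forces involving spectators are then bounded. This modification will be removed at the end.

Electrons 2 and 3 take turns to meet the ion. Let $Q$ be the position, relative to $c$, of the one that meets it next, and let $Y$ be that of the other, the \emph{far} electron. After each turn we exchange their names and reflect the plane.

\begin{definition}
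A state together with a length $a>0$ is an \emph{arrival} if, in units $a$,
\begin{gather*}
R=D,\qquad \dot R<0,\qquad 0\le h_Q\le\mu^2,\qquad |h_z+\tfrac12|\le\delta,\\
|\dot Y|\le2,\qquad |\arg(Y/\dot Q)|\le\delta^3,\qquad \eps^{-1}\le|Y|\le\eps a^{-3/2}.
\end{gather*}
Its \emph{coordinates} are $p=(\arg(-\dot Q)-g_z-\gamma_0,\ G_z,\ G_Q,\ \ell)$, where $\ell$ is a real lift of the mean anomaly.
\end{definition}

The numbers $h_Q$, $h_z$ and $p$ determine the state of $(z,Q)$ up to rotation. Let $P(\omega,h_*)$ be the same coordinates for the state at $R=D$ in Proposition \ref{prop:fall}. By that proposition, \eqref{eq:Gamma} and compactness, there is a $B=B(\eta)$ such that $P$ takes its values in the box
\[
\cQ=[-\tfrac\delta2,\tfrac\delta2]\times[-\delta^3,\delta^3]\times[-1,1]\times[-B,B].
\]

The plan is as follows. A family of arrivals whose coordinates fill $\cQ$ contains the solutions of Proposition \ref{prop:fall}. After the meeting, the ion flies to the far electron. There the parameters $x_1$, $x_2$, $x_3$ and $\lambda$ control, in this order, the four coordinates of the next arrival. So the new family fills $\cQ$ again, and the procedure can be repeated.

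\subsection{The Flight}

Let $\cK$ be a compact metric space that parametrises a continuous family of arrivals, with continuous coordinates $p:\cK\to\cQ$. On the subset of $\cK\times\cS$ where $\Theta(\omega,h_Q(\zeta))=0$, let $\Theta'$ be the value of $h_z$ at $R=D$ for the solution $\omega$, minus its value for the arrival $\zeta$. Define the \emph{matched set}
\[
\cW=\{(\zeta,\omega):\ \Theta=0,\ \Theta'=0,\ P=p(\zeta)\}.
\]
For $(\zeta,\omega)\in\cW$, the state of $(z,Q)$ at $\zeta$ is that of the solution $\omega$, up to a rotation which we take to be the identity.

Put $a'=a\rho/s^2$, and measure time in units $a'$ from the meeting. Choose $T=T(\eta)\to\infty$ so slowly that the convergence in Lemma \ref{lem:rutherford} holds up to time $T$. The part of the solution from the arrival until time $T$ is the \emph{encounter}.

For fixed $\eta$, the encounters of system \eqref{eq:three} form a compact family. In units $a$ the far electron exerts forces $O(\eps^2)$ during an encounter, and the spectators exert forces $O(a^2)$, where $a\le\eps^{4/3}$. Their effect therefore tends to $0$ with $\eps$. We take $\eps$ so small that all such effects are negligible compared with the error terms below, and that no collision is created between the arrival and the meeting.

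\begin{lemma}\label{lem:flight}
Let $(\zeta,\omega)\in\cW$, and work in units $a'$. Put $\Lambda=s^2|Y(\zeta)|/\rho$, where $Y(\zeta)$ is measured in units $a$. There is a first time $t_*>T$ at which $|Y|=D$ or $Y\cdot\dot Y=0$. It is continuous on $\cW$, and $t_*=(1+O(\delta))\Lambda/\mu$. On $[T,t_*]$,
\[
\dot Q=e^{i\theta}+o(1),\qquad \dot Y=\mu(e^{i\theta}+o(1)),\qquad h_z=-\tfrac12+o(1),\qquad G_z=sx_2+o(1),
\]
and $g_z=O(\delta^2)+o(1)$. The mean anomaly has a continuous lift with $\ell(t_*)=(1+o(1))t_*$. For some $\beta$ with $|\beta|\le\delta^3$,
\begin{equation}\label{eq:aim}
(Y\times\dot Y)(t_*)=-\mu\Lambda\bigl(\sin(x_3-\beta)+o(1)\bigr).
\end{equation}
Finally, for each fixed $t_0>0$ and all $t\in[t_0,t_*]$,
\begin{equation}\label{eq:Gflight}
G_z(t)=G_z(t_*)+\eta\bigl(J_x(t)+o(1)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
At time $T$ the values of $\dot Q,h_z,G_z,g_z$ follow from Lemma \ref{lem:rutherford}, as $k=o(1)$. The vector $\dot Y-\dot Q/(M+2)$ is the velocity of the far electron relative to the centre of mass of the other three active bodies. It is $O(1)$ in units $a$, and so $o(\mu)$ in units $a'$ by \eqref{eq:rho}. This gives $\dot Y(T)$. At the arrival, $\arg(-\dot Q)=\theta-x_3+o(1)$ by Proposition \ref{prop:fall}. With $\beta=\arg(Y/\dot Q)$ at the arrival, it follows that
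\begin{equation}\label{eq:Y}
Y(T)=-\Lambda\bigl(e^{i(\theta-x_3+\beta)}+o(1)\bigr).
\end{equation}

Let $t'$ be a time, not later than the first stopping time, up to which $|\dot Q-e^{i\theta}|\le\delta$, $|\dot Y/\mu-e^{i\theta}|\le\delta$ and $|z|\le3$. Then $t'\le2\Lambda/\mu$, and on $[T,t']$
\begin{equation}\label{eq:dist}
|Q|\ge t/2,\qquad |Y|\ge\max\{D,\mu(t'-t)/2\},\qquad |Q-Y|\ge\Lambda/2.
\end{equation}
For the middle inequality, project $Y$ on $\dot Y(t')$ and use $(Y\cdot\dot Y)(t')\le0$. Hence $\int|Q|^{-2}dt\le4/T$ and $\int|Y|^{-2}dt\le4/(\mu D)=4\mu^2$. The equations of motion give
\[
|\ddot Q|\le C\bigl(|Q|^{-2}+|Y|^{-2}\bigr)+e,\qquad |\ddot Y|\le C\bigl(\mu|Q|^{-2}+|Y|^{-2}\bigr)+e,
\]
and the forcing of $z$ is at most $C\eta(|Q|^{-2}+|Y|^{-2})+e$. Here $e=C\Lambda^{-2}+C_Na'^2$ accounts for the repulsion of the two outer electrons and for the spectators. Since $\Lambda\ge1/\eps$ and $a'^2\Lambda\le\eps$, the product $e\Lambda/\mu$ tends to $0$ with $\eps$. So $\dot Q$ changes by $o(1)$ and $\dot Y$ by $o(\mu)$. By Lemma \ref{lem:forced}, $h_z$, $G_z$ and $A_z$ change by $o(\eta)$.

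The assumed inequalities therefore persist until the stopping time. With \eqref{eq:Y} this gives the value of $t_*$ and \eqref{eq:aim}. Near $t_*$ we have $|Y||\ddot Y|=o(\mu^2)$, so $Y\cdot\dot Y$ is strictly increasing there. Before its zero, $|Y|$ is strictly decreasing. Hence $t_*$ is continuous.

Lift the mean anomaly by choosing it in $(-\pi,0)$ at the time $t_1/2$, where $t_1$ is as in Section \ref{sec:uncoupled}. Lemma \ref{lem:forced} then gives $\ell(t_*)$. Formula \eqref{eq:Gflight} follows from $\dot G_z=\eta\,z\times F$ and Lemma \ref{lem:rutherford} on $[t_0,T]$, and from the bound $o(\eta)$ on $[T,t_*]$.
\end{proof}

\subsection{Essential Maps}

The phrase ``fills $\cQ$'' is made precise by the following variant of the universal maps of Holszty\'nski \cite{Hol}. It plays the role of the covering relations of \cite{ZG}.

\begin{definition}
A continuous map $p$ from a compact metric space $\cK$ to $\cQ$ is \emph{essential} if the following holds. For every box $\cS'$ and every continuous map $(f_1,f_2):\cK\times\cS'\to\cQ\times\cS'$, there is a point $(\zeta,\omega')$ at which $f_1=p(\zeta)$ and $f_2=\omega'$. We require $\cK\neq\emptyset$.
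\end{definition}

By Brouwer's theorem, the identity of $\cQ$ is essential.

\begin{lemma}\label{lem:essential}
Let $p$ be essential and let $p':\cW\to\R^4$ be continuous. Suppose that, for each $i\le4$, the values of $p_i'$ on the $i$-th pair of faces of $\cS$ lie beyond opposite ends of the $i$-th edge of $\cQ$. Then the restriction of $p'$ to $\cK'=(p')^{-1}(\cQ)$ is essential.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:fall}, $\Theta$ has opposite signs on the faces $k=\pm k_0$. Likewise $\Theta'$, where it is defined, has opposite signs on the faces $E=-1$ and $E=-\frac14$.

Let $(f_1,f_2):\cK'\times\cS'\to\cQ\times\cS'$ be given. By Tietze's theorem, extend $f_1,f_2,P,\Theta'$ and $p'$ to $\cK\times\cS\times\cS'$, keeping the values of $f_1,f_2,P$ in their boxes. Let $H=(p'-f_1,\Theta,\Theta')$. Change the signs of its components so that, where they were originally defined, $H_i$ is negative on the lower and positive on the upper $i$-th face of $\cS$. Let $\pi$ be the nearest-point projection onto $\cS$.

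Since $p$ is essential, there is a point $(\zeta,\omega,\omega')$ at which
\[
P=p(\zeta),\qquad \omega=\pi(\omega-H),\qquad f_2=\omega'.
\]
The middle equation implies that $H_i=0$, unless $\omega$ lies on an $i$-th face and $H_i$ has the wrong sign. It follows first that $\Theta=0$, and then that $\Theta'=0$. So $(\zeta,\omega)\in\cW$, and the same reasoning gives $p'=f_1\in\cQ$. Thus $(\zeta,\omega)\in\cK'$, and this is the required point.
\end{proof}

\subsection{Gluing Together}

Call a family of arrivals a \emph{stage} if $p:\cK\to\cQ$ is essential and $\max|Y|\le2\min|Y|$ on $\cK$.

\begin{proposition}\label{prop:step}
For every stage $\cK$ there is a compact set $\cK'\subset\cW$ whose states at time $t_*$, with the lengths $a'$, form a stage. From the old arrival to the new one, $a^{3/2}|Y|$ is at least halved and $a|Y|$ is at least tripled. The time that elapses, in the original units, is at most the old value of $a^{3/2}|Y|$.
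\end{proposition}

\begin{proof}
Let $s_0$ be the value of $s$ at $x=0$. Choose an integer $j$ with
\[
\bigl|2\pi j-s_0^2e^{\tau/\eta}\mu^{-1}\min\nolimits_\cK|Y|\bigr|\le\pi.
\]
At time $t_*$, exchange the outer electrons, reflect the plane, and subtract $2\pi j$ from the mean anomaly. Since $\gamma_0=\pi-\theta_0$, Lemma \ref{lem:flight} gives the new coordinates
\begin{align*}
p_1'&=-x_1+O(\delta^2)+o(1),& p_2'&=-sx_2+o(1),\\
p_3'&=\mu\Lambda\bigl(\sin(x_3-\beta)+o(1)\bigr),& p_4'&=2\pi j\Bigl((1+O(\delta))e^{-\lambda}\frac{|Y(\zeta)|}{\min_\cK|Y|}-1\Bigr).
\end{align*}
Both $\mu\Lambda$ and $j$ tend to $\infty$ as $\eps\to0$. So the hypothesis of Lemma \ref{lem:essential} holds on the faces $x_1=\pm\delta$, $x_2=\pm\delta^2$, $x_3=\pm\delta^2$ and $\lambda=\pm2$. Hence $p'$ is essential on $\cK'=(p')^{-1}(\cQ)$.

It remains to check that these states are arrivals. If $Y\cdot\dot Y=0$ at $t_*$, then $|p_3'|\ge D\mu/2>1$. On $\cK'$ the flight therefore ends at $|Y|=D$, with $|Y|$ decreasing. The Kepler energy of $Y$ there is $(\frac12+o(1))\mu^2$. The new far vector is $Q(t_*)=t_*(e^{i\theta}+o(1))$. It has speed at most $2$, and it makes an angle $o(1)$ with $\dot Y$. On $\cK'$ we have $t_*=(1+o(1))2\pi j$, so its length varies by less than a factor $2$. Finally,
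\[
a't_*=(1+O(\delta))\frac{a|Y(\zeta)|}\mu,\qquad a'^{3/2}t_*=(1+O(\delta))\frac{\sqrt\rho}{s\mu}\,a^{3/2}|Y(\zeta)|.
\]
By \eqref{eq:rho}, these give the remaining conditions on an arrival and the stated growth and decay. The second formula also bounds the duration of the flight. The encounter lasts at most $C(\eta)a^{3/2}$, which is much less than $a^{3/2}|Y(\zeta)|$.
\end{proof}

For the first stage take $\cK_0=\cQ$ and $p$ the identity, with
\[
a=\eps^2,\qquad h_Q=\tfrac12\mu^2,\qquad h_z=-\tfrac12,\qquad \dot Q>0,\qquad Y=\eps^{-2},\qquad \dot Y=0.
\]
Put the centre of mass $\bar q$ of the active bodies at rest at the origin, and the spectators at rest at $10i,20i,\dots$ in the original units. Proposition \ref{prop:step} gives non-empty compact spaces $\cK_n$ and projections $\cK_{n+1}\to\cK_n$. Their inverse limit is non-empty. Any point of it is a regularised solution that passes through infinitely many matched arrivals in a total time $t^+\le2\eps$. Since $a|Y|\to\infty$, \eqref{eq:dist} shows that the distance between electrons 2 and 3 tends to infinity.

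\subsubsection*{Absence of collisions}
Among the active bodies, only a collision $z=0$ after a meeting has not yet been excluded. Each flight ends at a matched arrival. By Proposition \ref{prop:fall}, and because of the reflection,
\[
G_z(t_*)=-\eta\bigl(I(\Gamma,E)+o(1)\bigr),
\]
where $\Gamma$ and $E$ belong to the next encounter. They satisfy $|\Gamma-\gamma_0|\le\delta$ and $|E+\frac12|\le2\delta$. For a small fixed $t_0$, Lemma \ref{lem:rutherford} gives $z\ne0$ on $[0,t_0]$. For $t\ge t_0$, \eqref{eq:Gflight} gives
\[
G_z(t)=\eta\bigl(J_x(t)-I(\Gamma,E)+o(1)\bigr).
\]
For $t\le T$, \eqref{eq:nocoll} and Lemma \ref{lem:rutherford} show that $z(t)\ne0$ or $G_z(t)\ne0$. For $t\ge T$ we have $J_x(t)=o(1)$, so $G_z(t)\ne0$. A collision would require $z=0$ and $G_z=0$ at the same time. Hence there is none.

\subsubsection*{Removal of the modification}
In this paragraph we use the original units, and ``small'' means tending to $0$ with $\eps$, uniformly in $n$. The spectators and $\bar q$ move by small amounts, because the forces on them are bounded and $t^+\le2\eps$. A force exerted by a spectator acts along a line through that spectator, so its torque about $\bar q$ is bounded. The angular momentum of the active bodies about $\bar q$ therefore stays small. Measure positions from $\bar q$, and let $y_n$ be the position of the far electron at the $n$-th arrival. The other three active bodies have internal angular momentum $O(\sqrt a)$ there, so $y_n\times\dot y_n$ is small. Also $|y_n|\ge2^{n-1}$. At that time all active bodies are within a small distance of the line $\mathcal L_n=\R y_n$, and within $|y_n|$ of $\bar q$.

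During an encounter the active bodies move by small amounts. During a flight, the ion and each outer electron deviate from uniform motion between their end points by at most $\int\min(t,t_*-t)|\text{acceleration}|\,dt$. The far electron deviates from the uniform motion with its initial velocity by at most $\int(t_*-t)|\text{acceleration}|\,dt$. By \eqref{eq:dist}, both quantities are
\[
O\bigl(a'\mu^{-2}\log t_*+(a'^{3/2}t_*)^2\bigr)
\]
in the original units. This is small, because $a'^{3/2}t_*\le\eps$.

So the far electron ends its flight within a small distance of $\mathcal L_n$. It is then also within a small distance of $\mathcal L_{n+1}$, and by \eqref{eq:rho} it is at least $|y_n|/2$ from $\bar q$. The angle between the two lines is therefore a small multiple of $1/|y_n|$. It follows that, between the two arrivals, all active bodies stay within a small distance of $\mathcal L_{n+1}$. Summing the angles shows that each $\mathcal L_n$ makes a small angle with the real axis. The active bodies thus never leave the region $|\im q|\le1+|\re q|$. The spectators stay at distance more than $1$ from this region and from each other, so the modified potentials are never used.

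We have a collision-free solution of \eqref{eq:atom}, and the main theorem is proved.

\begin{thm}\label{thm:main}
For every $K\ge1$ there is a $Z_0$ with the following property. If $Z\ge Z_0$ and $Z/K\le M\le e^{KZ}$, then the atom \eqref{eq:atom} has a non-collision singularity if and only if $N\ge3$. For $N\ge3$ the solution can be taken to be planar. The distance between two of its electrons tends to infinity in finite time, while the nucleus and a third electron travel back and forth between them infinitely often.
\end{thm}

\section{Concluding Remarks}

Painlev\'e's problem has been solved for heavy atoms, with the least possible number of electrons. A planar solution is also a spatial one, so the theorem holds in $\R^3$. Three features of the passage near triple collision are responsible for the result.
\begin{itemize}
\item The fall can be prolonged down to the scale $e^{-\tau/\eta}$. This makes the recoil large enough to reverse a nucleus much heavier than the electrons.
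\item During the fall the angle between the two electrons drifts from nearly $\pi$ to nearly $0$. At its start this is the instability of the collinear configuration known from the work of Wannier \cite{Wannier}; see also \cite{CLT}. The drift, together with one Rutherford scattering, moves the bound electron to the opposite side of the nucleus, where the next encounter needs it.
\item The angular momentum of the bound electron changes sign after each meeting. By Lemma \ref{lem:torque} it does so strictly between two pericentres, which is why no binary collision occurs.
\end{itemize}

The proof needs $Z$ to be large, and it leaves open the case of a given light atom such as lithium. It also needs the nucleus to move, so it says nothing about a fixed nucleus. Whether the singular solutions of an atom form a set of measure zero is not addressed here.

\end{document}
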